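\documentclass{amsart}
\usepackage{tikz,amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sub}{Sub}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Piecewise Boolean algebras and their word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
  We prove that the propositional logic of piecewise Boolean algebras, introduced by Kochen and Specker in 1965, is undecidable, as is every logic between it and that of Hilbert space.
  The reason is a coordinatisation theorem: Boolean operations on commeasurable elements suffice to carry out the multiplication of an arbitrary group.
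  In particular, a colimit of finitely many finite Boolean algebras can have unsolvable word problem.
\end{abstract}

\section{Introduction}

Classical logic applies to any collection of questions that can be answered together. Not every collection is like that. You can find out how long a dry match burns, or whether it lights after a night in the rain, but not both for the same match. A \emph{piecewise} (or \emph{partial}) \emph{Boolean algebra} records which propositions are commeasurable, and provides connectives only between those. Kochen and Specker introduced these structures as the logic of quantum theory~\cite{ks:structures,ks:hidden}. Their characteristic axiom goes back to Specker~\cite{specker}: propositions that are commeasurable in pairs are commeasurable all together.

The attraction of this setting is that every single step of reasoning is classical. A piecewise Boolean algebra $P$ is the colimit of its Boolean subalgebras~\cite{vdbh}, and Heunen~\cite{heunen} studies $P$ through the domain $\Sub(P)$ that they form. He remarks in passing that colimits are hard to compute. So how much can be built by gluing finitely many finite classical pieces? In logical form: which classical tautologies remain valid in all piecewise Boolean algebras? Kochen and Specker showed that not all do~\cite{ks:hidden}, and gave a complete proof calculus for those that do~\cite{ks:calculus}.

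This paper shows that no algorithm answers these questions. Our main result, Theorem~\ref{thm:main}, turns a word $w$ in a finitely presented group into a classical tautology $\varphi_w$. If $w=1$, then $\varphi_w$ is valid in every piecewise Boolean algebra. If $w \neq 1$, then $\varphi_w$ takes the value $0$ at some projections on Hilbert space. Hence the Kochen--Specker calculus is undecidable, and so is validity in every class of algebras that contains the Hilbert space example. Validity stays undecidable if we allow only finite algebras, or only algebras whose domains have a fixed finite height. Moreover, a single finite diagram of Boolean algebras with at most sixteen elements has a colimit with unsolvable word problem.

The proof starts from an identity. For a complex number $g$ of modulus one, let $x_g^{ij}$ project onto the line through $g\delta_i-\delta_j$ in $\C^4$, where $\delta_1,\ldots,\delta_4$ is the standard basis. Writing $\oplus$ for exclusive or,
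\[
  x_{gh}^{14} = \big( (x_g^{12} \oplus x_h^{34}) \oplus (x_g^{13} \oplus x_h^{24}) \big) \oplus x_1^{23},
\]
and each $\oplus$ is applied to commuting projections. The same holds for noncommuting unitaries $g$ and $h$. That the two inner brackets commute looks like an accident of linear algebra, and an abstract algebra need not share infinitely many such accidents. We show that, with eight indices instead of four, finitely many of them imply all others by Specker's axiom alone. So does associativity of the resulting product.

For Hilbert spaces, undecidability is known. It follows from Slofstra's theorems on linear systems~\cite{slofstra:tsirelson,slofstra:closed}, as observed by Fritz~\cite{fritz} and by Atserias, Kolaitis and Severini~\cite{aks}; see also Dawar and Shah~\cite{ds}. Those arguments refute a formula by multiplying noncommuting operators, which cannot be done in a piecewise Boolean algebra, so they leave the calculus itself untouched. Our proof does not use them, and recovers their conclusion. We understand that~\cite{ds} also announces an $\mathsf{NP}$ upper bound for satisfiability in the class of all nontrivial algebras. We have not examined that argument, but for the standard definition such a bound is incompatible with Proposition~\ref{prop:sign} and Lemma~\ref{lem:central} below.

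Several ingredients have older relatives. Frames and coordinatisation are due to von Neumann~\cite{vonneumann}, and Dye~\cite{dye} multiplied unitaries by means of their graphs. Lipshitz~\cite{lipshitz} and Roddy~\cite{roddy} used frames for word problems in modular lattices and ortholattices. All of them take joins of elements that are not commeasurable. Turning a word into a central involution is Slofstra's device~\cite{slofstra:tsirelson}. Conway and Kochen found an infinite, finitely generated piecewise Boolean algebra of projections (see~\cite{smith}), but there Hilbert space supplies the commeasurabilities. What is new here is that they can be derived.

The paper is organised as follows. Section~\ref{sec:pbool} fixes terminology for formulas and presentations. Section~\ref{sec:cubes} proves two lemmas about cubes, from which Section~\ref{sec:groups} builds coordinate groups. Section~\ref{sec:word} shows that every finitely presented group occurs in a finitely presented algebra, and Section~\ref{sec:undecidability} proves the main result. Section~\ref{sec:future} lists some open questions.

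\section{Piecewise Boolean algebras}\label{sec:pbool}

\begin{definition}\label{def:pbool}
  A \emph{piecewise Boolean algebra} is a set $P$ with a reflexive symmetric relation $\odot$, called \emph{commeasurability}, constants $0$ and $1$, a unary operation $\neg$, and binary operations $\wedge$ and $\vee$ defined on commeasurable pairs. Every set of pairwise commeasurable elements must lie in a set of pairwise commeasurable elements that is a Boolean algebra under these operations. \emph{Morphisms} preserve $\odot$, the constants and the operations. We call $P$ \emph{trivial} when $0=1$.
\end{definition}

The projections on a Hilbert space $H$ form an example $\Proj(H)$, where $\odot$ is commutation. So do the idempotents of any ring, and the elements of any orthomodular lattice~\cite{kalmbach}.

For $a \odot b$, write $a \oplus b = (a \wedge \neg b) \vee (\neg a \wedge b)$. Sums of pairwise commeasurable elements can be computed in a Boolean algebra, so their order and bracketing are irrelevant. We will use the following instance of the axiom constantly:
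\begin{equation}\label{eq:specker}\tag{S}
  \text{if } a \odot b,\ a \odot c \text{ and } b \odot c, \text{ then } (a \oplus b) \odot c.
\end{equation}

\begin{definition}
  \emph{Formulas} are built from variables by $\neg$, $\wedge$ and $\vee$. Under an assignment of elements of $P$ to the variables, a formula is \emph{defined} when each binary connective in it is applied to commeasurable values. It is \emph{valid} in $P$ when it has value $1$ whenever it is defined.

  A \emph{presentation} is a finite set of formulas, called \emph{relations}, in a finite set of variables. A \emph{solution} in $P$ is an assignment under which all relations are defined and have value $1$.
\end{definition}

We may use $\alpha \odot \beta$ and $\alpha=\beta$ as relations, abbreviating $(\alpha \wedge \beta) \vee \neg(\alpha \wedge \beta)$ and $\neg(\alpha \oplus \beta)$. Morphisms preserve definedness and values of formulas, and hence solutions. The next two lemmas connect presentations to colimits and to validity.

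\begin{lemma}\label{lem:colimit}
  Every presentation has a universal solution. It lives in the colimit of a finite diagram of Boolean algebras with at most sixteen elements.
\end{lemma}
\begin{proof}
  For each variable and each subformula $\alpha$ of a relation, take a free Boolean algebra on one generator $[\alpha]$. For each subformula $\alpha \wedge \beta$, take a free Boolean algebra on two generators $u,v$, and maps sending $[\alpha]$, $[\beta]$, $[\alpha \wedge \beta]$ to $u$, $v$, $u \wedge v$. Do likewise for disjunctions. For a negation, send $[\neg\alpha]$ to $\neg[\alpha]$. For a relation $\alpha$, send $[\alpha]$ to $1$ in the two-element algebra. Cocones with vertex $P$ are precisely solutions in $P$, and piecewise Boolean algebras have all colimits~\cite{vdbh}.
\end{proof}

\begin{lemma}\label{lem:formula}
  From a presentation $R$ one can compute a formula $\varphi$ in the same variables with the following properties.
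  \begin{enumerate}[(a)]
    \item Any solution of $R$ gives $\varphi$ the value $0$.
    \item If $\varphi$ is not valid in $P$, then $R$ has a solution in a nontrivial piecewise Boolean algebra whose underlying set is a subset of $P$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\rho$ be the conjunction of the relations, and $\varphi = \neg\big(\rho \wedge \bigwedge_v (\rho \odot v)\big)$, where $v$ ranges over the variables. Part (a) is clear.

  For (b), suppose that $\varphi$ is defined and differs from $1$. Then $\rho$ has a value $r \neq 0$, and all variables take values in the subalgebra $P'=\{a \in P \mid a \odot r\}$. The set $P_r=\{a \in P' \mid a \wedge r = a\}$ is a nontrivial piecewise Boolean algebra with top element $r$ and negation $a \mapsto r \wedge \neg a$. Moreover $a \mapsto a \wedge r$ is a morphism $P' \to P_r$. Both claims follow by enlarging a pairwise commeasurable set, together with $r$, to a Boolean algebra. This morphism sends the value of $\rho$ to the top element, and hence also the value of each conjunct.
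\end{proof}

\section{Squares and cubes}\label{sec:cubes}

This section derives new commeasurabilities from old ones in a fixed piecewise Boolean algebra $P$. Call $(a,b,c)$ a \emph{triad} when $a \odot b$ and $a \oplus b=c$. The three elements are then pairwise commeasurable, and the notion is symmetric in them.

\begin{lemma}\label{lem:splitting}
  Let $(a',b',c')$ be a triad, and suppose that each of $a,b,c$ is commeasurable with each of $a',b',c'$. Then $(a,b,c)$ is a triad if and only if $(a \oplus a', b \oplus b', c \oplus c')$ is.
\end{lemma}
\begin{proof}
  If $(a,b,c)$ is a triad, all six elements are pairwise commeasurable, and we may compute in a Boolean algebra. Conversely, by~\eqref{eq:specker} each of the three sums is commeasurable with each of $a',b',c'$. So if the sums form a triad, the first half of the proof applies to them, and gives back $(a,b,c)$.
\end{proof}

\begin{definition}
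  A \emph{weighting} of a set assigns an element $[pq] \in P$ to each two-element subset $\{p,q\}$, in such a way that disjoint subsets receive commeasurable elements. A four-element subset $\{p,q,r,s\}$ is \emph{flat} when
  \[
    \big( [pq] \oplus [rs],\ [pr] \oplus [qs],\ [ps] \oplus [qr] \big)
  \]
  is a triad. This does not depend on the order of the four points.
\end{definition}

The model to keep in mind is that $[pq]$ is a transposition, and $\oplus$ is composition of commuting involutions. Flatness is then the multiplication table of the Klein four-group.

Consider a weighting of the cube $\F_2^3$. The cube has fourteen affine planes, in seven parallel pairs. For a vector $t \neq 0$, let $Z_t$ be the sum of the weights of the four pairs $\{p,p+t\}$. If a plane $\Pi$ is a union of two such pairs, let $Z_t(\Pi)$ be the sum of their two weights. Now let $\Pi$ and $\Pi'$ be the cosets of a subspace $\{0,t,u,t+u\}$. Then $Z_t = Z_t(\Pi) \oplus Z_t(\Pi')$, and similarly for $u$ and $t+u$. Weights from $\Pi$ are commeasurable with weights from $\Pi'$, so Lemma~\ref{lem:splitting} shows:
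\begin{equation}\label{eq:parallel}\tag{$*$}
  \text{if $\Pi'$ is flat, then $\Pi$ is flat precisely when $(Z_t,Z_u,Z_{t+u})$ is a triad.}
\end{equation}

\begin{lemma}\label{lem:thirteen}
  If thirteen planes of a weighted cube are flat, then so is the last one.
\end{lemma}
\begin{proof}
  Let the last plane be a coset of $\{0,t,u,t+u\}$, and pick $v$ outside this subspace. Any two of $v$, $v+t$, $v+u$ span another subspace, whose cosets are both flat. By~\eqref{eq:parallel}, the elements $Z_v$, $Z_{v+t}$, $Z_{v+u}$ are pairwise commeasurable, and their pairwise sums are $Z_t$, $Z_u$, $Z_{t+u}$. These sums therefore form a triad, and~\eqref{eq:parallel} applies once more.
\end{proof}

The second lemma produces a new element.

\begin{lemma}\label{lem:missing}
  Suppose that all pairs in the cube except $\{p,q\}$ have weights, that disjoint pairs have commeasurable weights, and that every plane not containing $\{p,q\}$ is flat. Then there is an element $[pq] \in P$ that is commeasurable with $[rs]$ whenever $r+s=p+q$, and that makes the three planes containing $\{p,q\}$ flat.
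\end{lemma}
\begin{proof}
  Put $v=p+q$, and choose a basis $t_1,t_2,t_3$ with sum $v$. The element $Z_t$ is available for all nonzero $t \neq v$. The span of two basis vectors does not contain $v$, so both its cosets are flat. As in~\eqref{eq:parallel}, it follows that $Z_{t_1},Z_{t_2},Z_{t_3}$ are pairwise commeasurable, with $Z_{t_m+t_n} = Z_{t_m} \oplus Z_{t_n}$ for $m \neq n$. Put
  \[
    D = Z_{t_1} \oplus Z_{t_2} \oplus Z_{t_3}.
  \]
  Then $(Z_{t_n},Z_{t_n+v},D)$ is a triad for $n=1,2,3$. Let $d_n$ be the weight of $\{p+t_n,q+t_n\}$. These are the other three pairs with sum $v$, so $d_1,d_2,d_3$ are pairwise commeasurable.

  Let $\Pi=\{p,q,p+t_1,q+t_1\}$, with complement $\Pi'$, and abbreviate
  \[
    a=Z_{t_1}(\Pi), \qquad b=Z_{t_1+v}(\Pi), \qquad a'=Z_{t_1}(\Pi'), \qquad b'=Z_{t_1+v}(\Pi').
  \]
  Since $\Pi'$ is flat, $(a',b',d_2 \oplus d_3)$ is a triad. Each of its entries is commeasurable with $a,b,a',b'$. By~\eqref{eq:specker}, each is therefore commeasurable with $Z_{t_1}=a \oplus a'$, with $Z_{t_1+v} = b \oplus b'$, and with the sum $D$ of these two. Adding the triads $(Z_{t_1},Z_{t_1+v},D)$ and $(a',b',d_2 \oplus d_3)$ by Lemma~\ref{lem:splitting} shows that
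  \[
    \big(a,\ b,\ D \oplus (d_2 \oplus d_3)\big)
  \]
  is a triad. Now $d_2$ and $d_3$ are commeasurable with $a$, with $b$, and with each other, and hence with $D=(a \oplus b) \oplus (d_2 \oplus d_3)$. By symmetry in the basis vectors, $D$ is commeasurable with $d_1$ as well.

  We may therefore define $[pq] = D \oplus d_1 \oplus d_2 \oplus d_3$. Then $(a,b,[pq] \oplus d_1)$ is the triad displayed above, so $\Pi$ is flat. The other two planes follow by symmetry.
\end{proof}

\section{Coordinate groups}\label{sec:groups}

We now use the cube to find groups inside $P$. From here on, $i,j,k,l$ denote distinct elements of $I=\{1,\ldots,8\}$.

An \emph{array} is a family $x=(x^{ij})$ of elements of $P$, one for each ordered pair of distinct indices. Its \emph{transpose} is given by $(x^*)^{ij}=x^{ji}$. Arrays $x$ and $y$ are \emph{compatible} when $x^{ij} \odot y^{kl}$ for all $i,j,k,l$. When we call some arrays pairwise compatible, this includes that each is compatible with itself.

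\begin{definition}\label{def:frame}
  Fix an array $e$ with $e^*=e$. Write $M(x,y,z)$ when $x,y,z,e$ are pairwise compatible, and
  \[
    \big( x^{ij} \oplus y^{kl},\ x^{ik} \oplus y^{jl},\ z^{il} \oplus e^{jk} \big)
  \]
  is a triad for all $i,j,k,l$. In a picture:
  \[\begin{tikzpicture}[font=\small,inner sep=2pt]
    \foreach \n in {0,1,2} {
      \node (i\n) at (4*\n,1) {$i$}; \node (j\n) at (4*\n+1.4,1) {$j$};
      \node (k\n) at (4*\n,0) {$k$}; \node (l\n) at (4*\n+1.4,0) {$l$};
    }
    \draw[->] (i0) to node[above] {$x$} (j0);
    \draw[->] (k0) to node[below] {$y$} (l0);
    \draw[->] (i1) to node[left] {$x$} (k1);
    \draw[->] (j1) to node[right] {$y$} (l1);
    \draw[->] (i2) to node[pos=.25,above] {$z$} (l2);
    \draw (j2) to node[pos=.25,above] {$e$} (k2);
    \node at (2.7,.5) {$\oplus$};
    \node at (6.7,.5) {$=$};
  \end{tikzpicture}\]
  We call $e$ a \emph{frame} when $M(e,e,e)$. A \emph{link} over a frame $e$ is an array $x$ satisfying $M(x,e,x)$, $M(e,x,x)$ and $M(x,x^*,e)$.
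\end{definition}

Fix a frame $e$ for the rest of this section. If $M(x,y,z)$, then
\begin{equation}\label{eq:product}\tag{$**$}
  z^{il} = \big( (x^{ij} \oplus y^{kl}) \oplus (x^{ik} \oplus y^{jl}) \big) \oplus e^{jk},
\end{equation}
so $z$ is determined by $x$ and $y$, and we write $z=xy$. Exchanging $i$ and $l$ shows that $M(x,y,z)$ is equivalent to $M(y^*,x^*,z^*)$. Replacing $(i,j,k,l)$ by $(j,i,l,k)$ shows that $M(x,x^*,e)$ is equivalent to $M(x^*,x,e)$. Hence the transpose of a link is a link.

The conditions on a link only mention that link and the frame. Nevertheless, they guarantee that products exist.

\begin{lemma}\label{lem:product}
  If $x$ and $y$ are compatible links, then there is an array $z$ with $M(x,y,z)$. It is compatible with every array that is compatible with $x$, $y$ and $e$.
\end{lemma}
\begin{proof}
  Fix $i$ and $l$. Give weights to all pairs in $I$ other than $\{i,l\}$ by
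  \[
    [ij]=x^{ij}, \qquad [jl]=y^{jl}, \qquad [jk]=e^{jk} \qquad (j,k \notin \{i,l\}).
  \]
  Disjoint pairs have commeasurable weights. A four-element set that contains $i$ but not $l$ is flat by $M(x,e,x)$. One that contains $l$ but not $i$ is flat by $M(e,y,y)$. One that contains neither is flat by $M(e,e,e)$.

  Split the other six indices into three pairs. Identify $I$ with $\F_2^3$ in such a way that these pairs and $\{i,l\}$ are the four cosets of a one-dimensional subspace. Lemma~\ref{lem:missing} shows that the right-hand side of~\eqref{eq:product} is defined when $\{j,k\}$ is any of the three pairs, and that it has the same value for all three. Thus any two disjoint pairs give the same value. Two pairs that meet are both disjoint from a third. So the value does not depend on $\{j,k\}$ at all, and we may call it $z^{il}$. The triad condition in Definition~\ref{def:frame} holds by construction.

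  Let $u$ be compatible with $x$, $y$ and $e$, and let $i,l,i',l'$ be distinct. Choose $j$ and $k$ different from these four indices. Then $u^{i'l'}$ is commeasurable with all five entries on the right of~\eqref{eq:product}, and hence with $z^{il}$ by~\eqref{eq:specker}. So $z$ is compatible with $u$. In particular $z$ is compatible with $x$, $y$ and $e$, and then, taking $u=z$, with itself.
\end{proof}

Next we show that a multiplication table that is correct at one base point is correct everywhere.

\begin{lemma}\label{lem:star}
  Let $x_{ab}$, for $a,b$ in a set $\Lambda$, be pairwise compatible arrays with $x_{aa}=e$ and $x_{ba}=x_{ab}^*$. Suppose that some $m \in \Lambda$ satisfies $M(x_{am},x_{mb},x_{ab})$ for all $a,b \in \Lambda$. Then $M(x_{ac},x_{cb},x_{ab})$ for all $a,b,c \in \Lambda$.
\end{lemma}
\begin{proof}
  Labelling the indices by elements of $\Lambda$ gives a weighting of $I$: if $i$ has label $a$ and $j$ has label $b$, put $[ij]=x_{ab}^{ij}=x_{ba}^{ji}$. Then $M(x_{ac},x_{cb},x_{ab})$ says precisely that four indices are flat whenever they are labelled $a,c,c,b$.

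  Given four indices with these labels, label the other four by $m$. Identify $I$ with $\F_2^3$ in such a way that the given indices form a plane. Each of the other thirteen planes contains at least two indices labelled $m$, and so is flat by hypothesis. Lemma~\ref{lem:thirteen} finishes the proof.
\end{proof}

We are ready for the coordinatisation theorem.

\begin{theorem}\label{thm:group}
  Let $e$ be a frame in a piecewise Boolean algebra. Every set of pairwise compatible links is contained in one that is a group, with multiplication~\eqref{eq:product}, unit $e$, and inverses $x^{-1}=x^*$.
\end{theorem}
\begin{proof}
  By Zorn's lemma the given set lies in a maximal set $G$ of pairwise compatible links. Then $G$ contains $e$ and is closed under transposition. For $a,b \in G$, the product $x_{ab}=a^*b$ exists by Lemma~\ref{lem:product}. By the same lemma, these products are compatible with all members of $G$, and therefore also with each other. They satisfy
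  \[
    x_{aa}=e, \qquad x_{ba}=x_{ab}^*, \qquad x_{ae}=a^*, \qquad x_{eb}=b.
  \]
  So Lemma~\ref{lem:star} applies with $\Lambda=G$ and $m=e$, and gives $M(x_{ac},x_{cb},x_{ab})$ for all $a,b,c \in G$. The instances
  \[
    M(x_{ab},x_{bb},x_{ab}), \qquad M(x_{aa},x_{ab},x_{ab}), \qquad M(x_{ab},x_{ba},x_{aa})
  \]
  say that $x_{ab}$ is a link. By maximality $x_{ab} \in G$, so $G$ is closed under products.

  Units and inverses are part of the definition of links. For associativity, we have just shown that
  \[
    (a^*c)(c^*b)=a^*b \qquad (a,b,c \in G).
  \]
  Taking $a=e$, $c=y^*$, $b=z$ gives $y^*(yz)=z$. Taking $a=x^*$, $c=y$, $b=yz$ then gives $(xy)z=x(yz)$.
\end{proof}

\section{The word problem}\label{sec:word}

Theorem~\ref{thm:group} lets us translate presentations of groups into presentations of piecewise Boolean algebras.

\begin{definition}
  Let $\Gamma$ be a group, given by a finite set $S$ of generators and finitely many relators. Take variables $e^{ij}$, and $s^{ij}$ for $s \in S$. For a word $w$ in the generators and their inverses, define formulas $w^{ij}$ as follows. The empty word gives $e^{ij}$, and $(s^{-1})^{ij}=s^{ji}$. For a longer word $us$ with last letter $s$, let $(us)^{il}$ be the right-hand side of~\eqref{eq:product} with $x=u$ and $y=s$, where $j<k$ are the least indices outside $\{i,l\}$.

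  The presentation $R(\Gamma)$ consists of the finitely many relations saying that $e$ is a frame, that the arrays $s \in S$ are pairwise compatible links, and that $w^{ij}=e^{ij}$ for each relator $w$.
\end{definition}

\begin{proposition}\label{prop:complete}
  A solution of $R(\Gamma)$ in $P$ gives a homomorphism from $\Gamma$ to a group of links in $P$. For each word $w$, the formulas $w^{ij}$ are defined, and their values are the entries of the image of $w$.
\end{proposition}
\begin{proof}
  Theorem~\ref{thm:group} puts the arrays $s \in S$ in a group of links. The second claim follows by induction on $w$. In particular, the relators are sent to the unit $e$.
\end{proof}

To see that nothing more collapses, we need solutions. Let $G$ be a countable group with a central element $J$ of order two. Call a subgroup \emph{elementary} when it contains $J$ and all its elements square to $1$. Such a subgroup is abelian.

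\begin{lemma}\label{lem:model}
  There is a nontrivial piecewise Boolean algebra $P(G,J)$, with distinct elements $p(g)$ for those $g \in G$ that square to $1$, such that:
  \begin{enumerate}[(a)]
    \item $p(J)=1$, and $\big(p(g),p(h),p(gh)\big)$ is a triad whenever $g$ and $h$ commute;
    \item there is a morphism $P(G,J) \to \Proj(\ell^2)$;
    \item if $G$ is finite, so is $P(G,J)$, and it has a morphism to some $\Proj(\C^n)$, $n \geq 1$;
    \item if elementary subgroups have order at most $2N$, then Boolean subalgebras of $P(G,J)$ have at most $2^N$ elements.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\lambda$ be the representation of $G$ by left translation on
  \[
    H=\{\xi \in \ell^2(G) \mid \xi(Jg)=-\xi(g) \text{ for all } g\}.
  \]
  Then $\lambda(J)=-1$. Applying the operators $\lambda(g)$ to $\delta_1-\delta_J$ shows that they are linearly independent as $g$ runs through representatives of $G/\{1,J\}$. So each operator in their span has a \emph{support}, the least union of cosets of $\{1,J\}$ needed to express it.

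  For an elementary subgroup $E$, the span of $\lambda(E)$ is a commutative $*$-algebra, so its projections form a Boolean algebra $B(E)$. If $E$ is finite, then $B(E)$ has $|E|/2$ atoms. Let $P(G,J)$ be the union of the $B(E)$, and call two projections commeasurable when they lie in a common $B(E)$. The supports of pairwise commeasurable projections consist of pairwise commuting elements that square to $1$. Together with $J$ these generate an elementary subgroup $E$, and all the projections lie in $B(E)$. This shows that $P(G,J)$ is a piecewise Boolean algebra, and proves (d).

  Part (a) holds for $p(g)=\frac{1}{2}(1-\lambda(g))$, because $1-2(p \oplus q)=(1-2p)(1-2q)$ for commuting projections. For (c), use the inclusion into $\Proj(H)$. For (b), follow it by $p \mapsto p \otimes 1$ on $H \otimes \ell^2$.
\end{proof}

Now let $\Delta$ be a countable group with a central element $\zeta$ of order two. View the wreath product $\Delta \wr S_8$ as the group of monomial $8$-by-$8$ matrices with entries from $\Delta$. The scalar matrix $\zeta$ is central in it, so we may form
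\[
  P[\Delta]=P(\Delta \wr S_8,\zeta).
\]
For $g \in \Delta$, let $t_g^{ij}$ be the monomial matrix with $g$ in position $(i,j)$, with $g^{-1}$ in position $(j,i)$, and with $1$ in the other six diagonal positions. It squares to $1$.

\begin{proposition}\label{prop:sound}
  For any homomorphism $\theta \colon \Gamma \to \Delta$, there is a solution of $R(\Gamma)$ in $P[\Delta]$ under which $w^{ij}$ has value $p(t_{\theta(w)}^{ij})$ for all words $w$.
\end{proposition}
\begin{proof}
  Put $x_g^{ij}=p(t_g^{ij})$ and $e=x_1$. Then $x_g^*=x_{g^{-1}}$. These arrays are pairwise compatible, because $t_g^{ij}$ commutes with $t_h^{kl}$. The matrices
  \[
    t_g^{ij}t_h^{kl}, \qquad t_g^{ik}t_h^{jl}, \qquad t_{gh}^{il}t_1^{jk}
  \]
  are obtained from the permutations $(ij)(kl)$, $(ik)(jl)$, $(il)(jk)$ by conjugating with the diagonal matrix that has $g$ in place $i$, $h^{-1}$ in place $l$, and $1$ elsewhere. So they commute and have product $1$, which gives $M(x_g,x_h,x_{gh})$. Hence $e$ is a frame, each $x_g$ is a link, and $x_gx_h=x_{gh}$. Assign $x_{\theta(s)}$ to each generator $s$.
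\end{proof}

\begin{theorem}\label{thm:word}
  Under the universal solution of $R(\Gamma)$, the formulas $u^{12}$ and $w^{12}$ have the same value if and only if $u=w$ in $\Gamma$. Consequently, there is a finite diagram of Boolean algebras with at most sixteen elements whose colimit, as a piecewise Boolean algebra, has unsolvable word problem.
\end{theorem}
\begin{proof}
  One direction is Proposition~\ref{prop:complete}. For the other, apply Proposition~\ref{prop:sound} to the inclusion of $\Gamma$ in $\Delta=\Gamma \times \Z/2$, and note that $g \mapsto p(t_g^{12})$ is injective. For the last claim use Lemma~\ref{lem:colimit}, with a finitely presented group whose word problem is unsolvable~\cite{boone}.
\end{proof}

Already for $\Gamma=\Z$, the theorem exhibits a finite diagram of finite Boolean algebras with infinite colimit.

\section{Undecidability}\label{sec:undecidability}

To get from the word problem to validity, we make the equation $w=1$ imply $0=1$. Let $\Gamma'$ be the free product of $\Gamma$ with the free group on two new generators $a$ and $b$. For a word $w$ in the generators of $\Gamma$, put
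\[
  W=[a,[b,w]], \qquad \text{where } [g,h]=ghg^{-1}h^{-1}.
\]
Let $R_w$ be the presentation $R(\Gamma')$ together with the single relation
\begin{equation}\label{eq:sign}\tag{$\dagger$}
  W^{12} \oplus W^{34} \oplus W^{56} \oplus W^{78} = \neg \big( e^{12} \oplus e^{34} \oplus e^{56} \oplus e^{78} \big).
\end{equation}

\begin{proposition}\label{prop:sign}
  Let $w$ be a word in the generators of $\Gamma$.
  \begin{enumerate}[(a)]
    \item If $R_w$ has a solution in a nontrivial algebra $P$, then some homomorphism from $\Gamma$ to a group of links in $P$ sends $w$ to a link other than $e$.
    \item If $\theta \colon \Gamma' \to \Delta$ is a homomorphism with $\theta(W)=\zeta$, then $R_w$ has a solution in $P[\Delta]$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  For (a), take the homomorphism of Proposition~\ref{prop:complete}. If it sent $w$ to $e$, it would also send $W$ to $e$. Then~\eqref{eq:sign} would make an element equal to its own negation, forcing $0=1$.

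  For (b), take the solution of Proposition~\ref{prop:sound}. We have
  \[
    t_\zeta^{12}t_\zeta^{34}t_\zeta^{56}t_\zeta^{78} = \zeta \cdot t_1^{12}t_1^{34}t_1^{56}t_1^{78},
  \]
  so~\eqref{eq:sign} follows from Lemma~\ref{lem:model}(a).
\end{proof}

\begin{lemma}\label{lem:central}
  Suppose that $w$ has nontrivial image in a quotient $K$ of $\Gamma$. Then there is a homomorphism from $\Gamma'$ to a countable group $\Delta$ that sends $W$ to a central element of order two. If $K$ is finite, we may take $\Delta$ finite.
\end{lemma}
\begin{proof}
  Let $D$ be the dihedral group of order eight, with generating reflections $\sigma,\tau$ and centre $\{1,\zeta\}$. Form $D^K \rtimes K$, where $K$ acts on functions $K \to D$ by translation. The graph on $K$ that joins $g$ to $w^{-1}g$ has no loops, and its vertices have degree at most two. So it has a proper colouring $b \colon K \to \{1,\sigma,\tau\}$. The commutator $c=[b,w]$ is the function $g \mapsto b(g)b(w^{-1}g)^{-1}$, none of whose values is central in $D$. Choose $a \colon K \to D$ such that no $a(g)$ commutes with $c(g)$. Commutators in $D$ are central, so $[a,c]$ is the constant function $\zeta$. This is central in $D^K \rtimes K$. Let $\Delta$ be the subgroup generated by $K$, $a$ and $b$.
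\end{proof}

Let $\varphi_w$ be the formula that Lemma~\ref{lem:formula} computes from $R_w$. Its variables do not depend on $w$. We can now prove the main result.

\begin{theorem}\label{thm:main}
  Let $\Gamma$ be a finitely presented group, and $w$ a word in its generators. The formula $\varphi_w$ is a classical tautology, and has the following properties.
  \begin{enumerate}[(a)]
    \item If $w=1$ in $\Gamma$, then $\varphi_w$ is valid in every piecewise Boolean algebra.
    \item If $w \neq 1$ in $\Gamma$, then $\varphi_w$ takes the value $0$ in $\Proj(\ell^2)$.
    \item The following are equivalent: $w=1$ in every finite quotient of $\Gamma$; $\varphi_w$ is valid in every finite piecewise Boolean algebra; $\varphi_w$ is valid in $\Proj(\C^n)$ for every $n$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Part (a) follows from Lemma~\ref{lem:formula}(b) and Proposition~\ref{prop:sign}(a). If $w \neq 1$, then $R_w$ has a solution in some $P[\Delta]$ by Lemma~\ref{lem:central} and Proposition~\ref{prop:sign}(b). Part (b) now follows from Lemma~\ref{lem:model}(b) and Lemma~\ref{lem:formula}(a).

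  We prove (c) in a cycle. A finite algebra has only finitely many links, so the argument for (a) shows that the first condition implies the second. Next suppose that $\varphi_w$ has a value $q \neq 1$ in $\Proj(\C^n)$. Let $A \subseteq \C$ be the ring generated by the matrix entries of the assignment and the inverse of one nonzero entry of $1-q$. As $A$ is finitely generated, its quotient by a maximal ideal is a finite field $F$. Reducing the assignment gives idempotents in $M_n(F)$ at which $\varphi_w$ is defined and differs from $1$. So the second condition implies the third. Finally, if $w$ survives in a finite quotient, then the argument for (b) with finite $\Delta$ and Lemma~\ref{lem:model}(c) gives $\varphi_w$ the value $0$ in some $\Proj(\C^n)$.

  It remains to consider the two-element algebra. Let $x$ be a link there, and put $d^{ij}=x^{ij} \oplus e^{ij}$. Then $M(x,e,x)$ and $M(e,e,e)$ give $d^{ij} \oplus d^{ik} \oplus d^{il}=0$. Varying $j$ shows that $d^{ij}$ is independent of $j$, and hence zero. So $e$ is the only link, and $\varphi_w$ is valid by Lemma~\ref{lem:formula}(b) and Proposition~\ref{prop:sign}(a).
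\end{proof}

\begin{corollary}\label{cor:classes}
  Validity is undecidable in every class of piecewise Boolean algebras that contains $\Proj(\ell^2)$, in particular in the class of all of them. It is also undecidable in the class of finite ones. In each case a fixed finite set of variables suffices.
\end{corollary}
\begin{proof}
  For the first claim, take $\Gamma$ with unsolvable word problem~\cite{boone}. For the second, we use that there is a finitely presented group for which no algorithm decides whether a word is trivial in every finite quotient. This goes back to Slobodskoi~\cite{slobodskoi}; see~\cite[Theorem~2.1]{bridsonwilton}.
\end{proof}

Thus derivability in the calculus of~\cite{ks:calculus} is undecidable. If $w \neq 1$ is trivial in all finite quotients, then $\varphi_w$ is a law of all finite piecewise Boolean algebras that fails in Hilbert space. Since commutation in an orthomodular lattice is expressed by an equation, the first claim also shows that the uniform word problem for orthomodular lattices is unsolvable; see~\cite{hardingwang} for the history of word problems for such lattices.

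In a Hilbert space of fixed finite dimension, validity is a first-order statement about real numbers, and so is decidable. The abstract counterpart of bounding the dimension is to bound the height of the domain $\Sub(P)$. This does not help.

\begin{corollary}\label{cor:height}
  Validity is undecidable in the class of piecewise Boolean algebras all of whose Boolean subalgebras are finite with at most $2^{14}$ atoms.
\end{corollary}
\begin{proof}
  Take $\Gamma$ torsion-free with unsolvable word problem. Boone's group will do, since it is built from free groups by HNN extensions~\cite[Chapter~12]{rotman}. By Theorem~\ref{thm:main}(a), it suffices to solve $R_w$ in a nontrivial algebra of the stated kind whenever $w \neq 1$.

  In that case $c=[b,w]$ has infinite order in the torsion-free group $\Gamma * \langle b \rangle$. Let $\zeta$ have order two, and let $\Delta$ be the HNN extension of $(\Gamma * \langle b \rangle) \times \langle \zeta \rangle$ by a letter $a$ with $aca^{-1}=c\zeta$ and $a\zeta a^{-1}=\zeta$. Then $\zeta$ is central and $W=\zeta$, so $R_w$ has a solution in $P[\Delta]$. Elements of finite order in an HNN extension are conjugate into the base group~\cite[Theorem~IV.2.4]{lyndonschupp}, so $\zeta$ is the only element of order two in $\Delta$. An elementary subgroup of $\Delta \wr S_8$ therefore contains at most $2^8$ diagonal matrices. Its image in $S_8$ is a $2$-group, and so has order at most $2^7$. Now apply Lemma~\ref{lem:model}(d) with $N=2^{14}$.
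\end{proof}

Heunen~\cite{heunen} asks how to extend the domain-theoretic description to orthomodular lattices. Our last result gives a limit to what finite data can reveal about this. Write $a \leq b$ when $a \odot b$ and $a \wedge b=a$, and call $P$ \emph{transitive} when $\leq$ is. Orthomodular lattices are transitive. Transitivity is also the logical exclusivity principle of Abramsky and Barbosa~\cite{abramskybarbosa}.

\begin{corollary}\label{cor:finite}
  No algorithm decides whether a finite piecewise Boolean algebra has a morphism to a nontrivial orthomodular lattice. The same holds with nontrivial transitive algebras as targets.
\end{corollary}
\begin{proof}
  We construct a finite algebra $Q$ that has a morphism to a transitive $P$ precisely when $R_w$ has a solution in $P$. That suffices, because $R_w$ has no nontrivial solution if $w=1$, and has one in $\Proj(\ell^2)$ otherwise.

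  Take a four-element Boolean algebra for each variable, and a free Boolean algebra on two generators $u,v$ for each occurrence of a binary connective in $R_w$. Identify all zeroes, and all ones. Each occurrence of a subformula names an element other than $0$ and $1$: a generator, $u \wedge v$, $u \vee v$, or the negation of one of these. A solution is the same as a morphism out of this union that satisfies finitely many inequalities $a \leq b$. Namely, two inequalities equate each operand with the corresponding generator $u$ or $v$, and $\neg a \leq a$ makes a relation $a$ equal to $1$.

  For each required inequality $a \leq b$, add new elements $m_1,m_2,m_3$, and glue on four eight-element Boolean algebras, generated by $a<m_1$, by $m_1<m_2$, by $m_2<m_3$, and by $m_3<b$. Any two of our Boolean algebras share at most one complementary pair besides $\{0,1\}$. A cycle of algebras linked by distinct such pairs must run through all four algebras of some chain, so there are no triangles. Hence pairwise commeasurable elements lie in a single one of the algebras, and their union $Q$ is a finite piecewise Boolean algebra.

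  A morphism from $Q$ to a transitive algebra satisfies the required inequalities. Conversely, a solution extends to $Q$ by giving $m_1,m_2,m_3$ the same value as $a$.
\end{proof}

\section{Future work}\label{sec:future}

The results above leave several questions open.

\begin{itemize}
  \item The bound in Corollary~\ref{cor:height} is surely far from optimal. What is the least height of $\Sub(P)$ at which validity becomes undecidable? Likewise, the cube needs eight indices; is there a coordinatisation theorem with fewer?

  \item Section~\ref{sec:cubes} rests on~\eqref{eq:specker}, which fails in general orthomodular posets. Can orthogonal sums alone generate coordinate groups?

  \item Theorem~\ref{thm:group} only uses exclusive or. For a unital C*-algebra $A$, the unitaries of $A$ appear as links in the projections of $M_8(A)$. If conjunction can be used to recover addition too, frames might lead to the intrinsic description of operator algebras that~\cite{heunen} asks for.

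  \item Is there a version of Higman's embedding theorem? That is, does every recursively presented piecewise Boolean algebra embed in a finitely presented one?
\end{itemize}

\end{document}
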